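# The decomposition theorem for compactified Jacobians with integer coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi\colon X\to B$ be the family of compactified Jacobians of a locally versal family of reduced curves with planar singularities and a marked smooth point. With rational coefficients, $R\pi_*$ is known to be the direct sum of the shifted intersection complexes determined by the smooth fibers. We prove that the same formula holds with integer coefficients, and modulo every prime. For one-dimensional sheaves of degree $n$ on the plane, and for sufficiently twisted Higgs bundles of rank $n$, we prove that it holds over the whole base once $n$ is inverted. For the plane, it fails modulo each prime dividing $n$.

MSC-class: 14H40 (Primary); 14D20, 32S60, 55N33 (Secondary).

## 1. Introduction

Let $C/B$ be a flat projective family of connected reduced curves of arithmetic genus $g$ over a smooth complex variety, with a section through the smooth locus. Assume that the singularities are planar and that the family is versal for them. Form a fine compactified Jacobian $\pi\colon X\to B$. Let $H$ be the local system formed by the first cohomology groups of the smooth curves. Then
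$$R\pi_*\mathbf Q\cong\bigoplus_{i=0}^{2g}IC\bigl(\Lambda^iH\bigr)[-i].\tag{1.1}$$
So the smooth curves determine the rational cohomology of every fiber.

For integral curves, (1.1) comes from Ngô's support theorem [23]; see Maulik and Yun [18] and Migliorini and Shende [20]. For reduced curves, it is due to Migliorini, Shende, and Viviani [22]. Chaudouard and Laumon [5] proved it over the whole base of the twisted Hitchin system, where the curves may be nonreduced, and Maulik and Shen [16] proved it for sheaves on the plane. Recently, de Cataldo, Kim, and Schnell [6] proved a support theorem for Lagrangian fibrations in general.

Does (1.1) hold with coefficients in $\mathbf Z$? Failing that, for which primes $\ell$ does it hold with coefficients in $\mathbf F_\ell$?

The proofs of (1.1) just cited begin with the decomposition theorem of [4], which requires coefficients of characteristic 0. Modulo $\ell$, that theorem fails already for the resolution of a quadric cone; see [12]. For a fixed map it fails at only finitely many primes, but they can be exponentially large in the dimension [25].

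Nevertheless, for compactified Jacobians there are no bad primes at all. According to Theorem (4.2), Formula (1.1) holds over $\mathbf Z$ and over every field. Hence the integral cohomology groups of a fine compactified Jacobian, torsion included, depend neither on the degree nor on the polarization.

Nonreduced curves are treated in Theorem (4.5). For stable sheaves supported on plane curves of degree $n$, and for sufficiently twisted Higgs bundles of rank $n$, Formula (1.1) holds over $\mathbf Z[1/n]$. For the plane, this ring is optimal by Remark (4.7). For the classical Hitchin system, (1.1) is false in general even over $\mathbf Q$. But Corollary (4.6) shows that $R\pi_*\mathbf Z[1/n]$ is still the sum of its perverse cohomology sheaves, and is independent of the degree.

The proof runs as follows. Let $\theta$ be the theta class of a smooth fiber. Since $\theta^g$ is divisible by $g!$, the hard Lefschetz theorem fails modulo every prime $\ell\le g$. However, each divided power $\theta^m/m!$ extends to an integral class on all of $X$, built from the Chern classes of the direct image of the universal sheaf. Taken together, the divided powers satisfy a substitute for hard Lefschetz that has no denominators, Lemma (2.2).

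We use this substitute twice, in an induction on the strata of $B$. First, over the strata already treated, it forces the direct image to split. Second, a class that obstructs (1.1) at the next stratum can be multiplied up, without being killed, until its degree is at least $2g$. But the fiber has dimension $g$, and we obtain a contradiction.

The splitting refines Deligne's criterion [9]. The induction by way of links follows de Cataldo and Migliorini [7], and the count of degrees follows Ngô [23]. Some strata are excluded by a submersion argument, taken from the theory of higher discriminants [21], [22]. What is new here is the use of divided powers. We use neither the decomposition theorem nor Formula (1.1) over $\mathbf Q$.

All varieties are complex and irreducible, and cohomology is taken in the classical topology. Throughout, $R$ is a subring of $\mathbf Q$. A *residue field* of $R$ is either $\mathbf Q$, or $\mathbf F_\ell$ for a prime $\ell$ not invertible in $R$.

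To summarize, Section 2 gives the splitting criterion, and Section 3 proves a general support theorem over $R$. Section 4 applies it to moduli spaces of sheaves on curves.

## 2. Splitting

**(2.1)** *Divided powers.* Let $H$ be a free $R$-module of rank $2g$. Let $\theta\in\Lambda^2H$ be *unimodular*; that is, $\theta=\sum_{j=1}^g x_j\wedge y_j$ in a suitable basis. On $\Lambda^\bullet H$, let $e$ be multiplication by $\theta$, and let $f$ be contraction with the dual form. Fix the sign of $f$ so that $[e,f]$ acts on $\Lambda^{g+w}H$ as the scalar $w$, the *weight*. Thus $\mathfrak{sl}_2$ acts. Set
$$e_m:=e^m/m!\quad\text{and}\quad f_m:=f^m/m!.$$

Each of $e$ and $f$ is a sum of commuting operators of square zero. So $e_m$ and $f_m$ preserve $\Lambda^\bullet H$, and they act on $\Lambda^\bullet H\otimes k$ for each residue field $k$. They commute with the automorphisms of $(H,\theta)$. So they are also defined when $H$ is a local system and $\theta$ is a global section of $\Lambda^2H$.

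**Lemma (2.2).** *For $m\ge w\ge1$, set $c_{m,w}:=(-1)^{m-w}\binom{m-1}{w-1}$. Then*
$$\sum_{m\ge w}c_{m,w}\,f_me_m=1\ \text{ in weight }-w,\qquad \sum_{m\ge w}c_{m,w}\,e_mf_m=1\ \text{ in weight }w.\tag{2.2.1}$$

**Proof.** By symmetry, it is enough to prove the first identity. We may check it over $\mathbf Q$, so on an irreducible representation, say of highest weight $w+2p$. There, $f_me_m$ acts in weight $-w$ as the scalar $\binom{p+m}{p}\binom{w+p}{m}$.

Form the polynomial $h(x):=\binom{x-1}{w-1}\binom{p+x}{p}$. Its degree is less than $w+p$, so
$$\sum_{m=0}^{w+p}(-1)^m\binom{w+p}{m}h(m)=0.$$
But $h(0)=(-1)^{w-1}$, and $h(m)=0$ for $0<m<w$. Hence the terms with $m\ge w$ sum to $(-1)^w$, as required.

**(2.3)** *Lefschetz modules.* By a *Lefschetz module*, let us mean a graded abelian group $V=\bigoplus V_w$, with only finitely many nonzero $V_w$, equipped with endomorphisms $e_m$ and $f_m$ of degrees $2m$ and $-2m$ that satisfy (2.2.1). Applying an additive functor to $\Lambda^\bullet H$, one exterior power at a time, yields a Lefschetz module.

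**Lemma (2.4).** *Let $V$ and $V'$ be Lefschetz modules.*

(1) *A nonzero graded subgroup of $V$ that is stable under all the $e_m$ contains a nonzero element of nonnegative weight.*

(2) *A homomorphism $d\colon V\to V'$ of negative degree that commutes with all the $e_m$ is zero.*

**Proof.** If $v\ne0$ has weight $-w<0$, then $e_mv\neq0$ for some $m\ge w$ by (2.2.1). Thus (1) holds.

To prove (2), say $d$ has degree $-s$, and suppose $dv\ne0$ with $v\in V_w$. If $w>0$, then
$$dv=\sum_{m\ge w}c_{m,w}\,e_m\,d(f_mv);$$
so $d$ is nonzero on some $V_{w'}$ with $w'\le-w$. If $w\le0$, then
$$dv=\sum_{m\ge s-w}c_{m,s-w}\,f_m\,d(e_mv);$$
so $d$ is nonzero on some $V_{w'}$ with $w'\ge|w|+2s$. Alternating these two steps, we find that the weights of $V$ are unbounded, a contradiction.

**(2.5)** *Intersection complexes.* Let $B$ be a smooth variety, and take coefficients in $R$ or in a residue field. We use the perverse $t$-structure of [4], shifted so that a local system placed in degree 0 is perverse. Denote its cohomology and truncation functors by ${}^p\mathcal H^i$ and ${}^p\tau_{\le i}$.

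Given a constructible complex $P$, choose a Whitney stratification adapted to it. For a point $b$ on a stratum of codimension $c$, let $N$ be a small normal slice at $b$. Then $P$ is perverse if and only if, for all $b$,
$$H^j(P_b)=0\ \text{ for }j>c\quad\text{and}\quad H^j_{\{b\}}(N,P)=0\ \text{ for }j<c.$$
A perverse $P$ has no nonzero subobject or quotient supported on a proper closed subset if and only if, whenever $c\geq1$,
$$H^c(P_b)=0\quad\text{and}\quad H^c_{\{b\}}(N,P)=0.\tag{2.5.1}$$
It is enough to check (2.5.1) at one point of each connected stratum.

When (2.5.1) holds, $P$ is the intermediate extension $IC(M)$ of its restriction $M$ to the open stratum. The functor $IC$ is additive and fully faithful, and it commutes with restriction to a submanifold transverse to the strata. We do not require $M$ to be semisimple.

**Proposition (2.6).** *Let $(H,\theta)$ be a local system as in (2.1) on a dense open subset of $B$, or its reduction to a residue field. Let $K$ be a bounded constructible complex on $B$ with ${}^p\mathcal H^i(K)=IC(\Lambda^iH)$ for all $i$. Assume there are maps $K\to K[2m]$ that generically induce the $e_m$ on cohomology sheaves. Then*
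$$K\cong\bigoplus_i IC(\Lambda^iH)[-i].$$

**Proof.** Set $Q_i:={}^p\mathcal H^i(K)$. Since $IC$ is fully faithful, the given maps induce $IC(e_m)$ on $\bigoplus Q_i$. Fix a perverse sheaf $P$, and form the spectral sequence
$$E_2^{j,i}=\operatorname{Hom}(P,Q_i[j])\Longrightarrow\operatorname{Hom}(P,K[i+j]).$$
Each column $E_2^{j,\bullet}$ is a Lefschetz module, and the differentials commute with the $e_m$. Suppose $E_r=E_2$ for some $r\ge2$. Then $d_r$ is a map of degree $1-r$ between Lefschetz modules; so $d_r=0$ by Lemma (2.4)(2). Thus the sequence degenerates.

Take $P:=Q_i$. Then the identity of $Q_i$ lifts to a map $Q_i[-i]\to K$, which induces the identity on ${}^p\mathcal H^i$. The sum of these maps is an isomorphism.

## 3. Supports

**(3.1)** *Divided polarizations.* Let $\pi\colon X\to B$ be a proper surjective map of smooth varieties, all of whose fibers have dimension $g$. Assume that, over a dense open subset $B^\circ$, the map is smooth and each fiber is isomorphic to an abelian variety. Then all the fibers are connected. Set $H:=R^1\pi_*R\,|\,B^\circ$; so $R^i\pi_*R\,|\,B^\circ=\Lambda^iH$.

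By a *divided polarization* over $R$, let us mean a sequence of classes $\theta_m\in H^{2m}(X,R)$ for $m\geq0$ such that, on the fibers over $B^\circ$, the class $\theta_1$ restricts to a unimodular class $\theta$, and $\theta_m$ restricts to $\theta^m/m!$. No relation among the $\theta_m$ is required on $X$ itself.

**(3.2)** *Harmless subvarieties.* Fix a divided polarization. Let us say that a point $b\in B$ *admits rank $a$* if there are a neighborhood $V$ of $b$ and a continuous action of a compact torus $T=(S^1)^{2a}$ on $\pi^{-1}V$ with these two properties:

- the action preserves every fiber;
- the pullback of $\theta_1$ under each orbit map is unimodular in $H^2(T,R)=\Lambda^2H^1(T,R)$.

Let $Z\subset B$ be a closed subvariety of codimension $c\ge1$. Call $Z$ *harmless* if one of the following conditions holds at a general point $b$ of $Z$:

(A) $b$ admits rank $a$ with $a>g-c$;

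(B) $b$ admits rank $a$ with $a=g-c$, and the fiber $X_b$ is irreducible;

(C) near $b$, there is a holomorphic function $\kappa$ that vanishes on $Z$ and such that $\kappa\circ\pi$ is a submersion at every point of $X_b$.

**Theorem (3.3).** *Under the conditions of (3.1), assume that $\pi$ has a divided polarization over $R$, and that every proper closed subvariety of $B$ is harmless. Then*
$$R\pi_*R\cong\bigoplus_{i=0}^{2g}IC(\Lambda^iH)[-i].\tag{3.3.1}$$
*Moreover, for every residue field $k$ and every $i$,*
$$IC(\Lambda^iH)\otimes^L_Rk\cong IC(\Lambda^iH\otimes k).\tag{3.3.2}$$
*So (3.3.1) holds as well with coefficients in $k$.*

**Proof.** First, fix a residue field $k$, and take cohomology with coefficients in $k$. Set $K:=R\pi_*k$ and $Q_i:={}^p\mathcal H^i(K)$ for $i\in\mathbf Z$. Since $X$ is smooth and $\pi$ is proper, Verdier duality interchanges $Q_i$ and $Q_{2g-i}$, up to a shift.

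Fix a Whitney stratification adapted to $\pi$ and to the $Q_i$. Let us prove (2.5.1) for all the $Q_i$ by induction on the codimension $c$ of the stratum. Let $Z$ be the closure of the stratum, and $b$ a general point of it. By induction, $Q_i=IC(\Lambda^iH\otimes k)$ on the union of the strata of smaller codimension. On that union, $K$ splits by Proposition (2.6), applied to cup product with the $\theta_m$.

Suppose (C) holds. Let $\phi_\kappa$ be the vanishing cycle functor, shifted so as to be $t$-exact [13, Ch. X]. It commutes with proper direct image; so $\phi_\kappa K=0$ near $b$. By exactness, $\phi_\kappa$ kills every subquotient of every $Q_i$ near $b$. But $\phi_\kappa$ is the identity on complexes supported on $Z$. Hence $Q_i$ has no nonzero subobject or quotient supported on $Z$ near $b$, and (2.5.1) holds.

Suppose (A) or (B) holds. Let $N$ be a small ball in a normal slice at $b$. Set
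$$N^*:=N-\{b\},\qquad Y:=\pi^{-1}N,\qquad Y^*:=\pi^{-1}N^*.$$
Then $Y$ is a connected complex manifold of dimension $c+g$, and $H^*(Y)=H^*(X_b)$. Further, $Y^*$ has the homotopy type of the boundary of $Y$, a closed oriented manifold.

The truncations of $K$ filter $H^*(Y)$ and $H^*(Y^*)$ compatibly. Let $F^jH^m$ be the image of $H^m({}^p\tau_{\le m-j}K)$. Since $K$ splits on $N^*$,
$$\operatorname{Gr}_F^jH^{i+j}(Y^*)=E^{j,i}\quad\text{where}\quad E^{j,i}:=H^j(N^*,Q_i).$$
Cup product with a class on $Y$ comes from a map $K\to K[r]$ on $N$. So it preserves $F$. On the $E^{j,\bullet}$, it induces the map obtained by functoriality from exterior multiplication on $\Lambda^\bullet H$.

The main step is to prove that restriction gives an injection:
$$H^*(Y)\hookrightarrow H^*(Y^*)/F^c.\tag{3.3.3}$$
Let $\mathcal N$ be the kernel. We begin by observing that
$$\mathcal N\text{ is zero in degrees at least }\min(2c+2a,\ c+g+a).\tag{3.3.4}$$
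Indeed, in Case (A), this minimum exceeds $2g$, and $\dim X_b=g$. In Case (B), it is equal to $2g$, and $H^{2g}(Y)$ has dimension 1. The class $\theta_g$ is nonzero on a smooth fiber, so it spans $H^{2g}(Y)$. But a class in $F^1$ vanishes on the smooth fibers, and $c\ge1$. So $\theta_g\notin\mathcal N$. Thus (3.3.4) holds.

Next, bring in the torus. Each of its $2a$ circles defines an operator $\iota_s$ of degree $-1$ on the cohomology of any invariant subspace: pull back under the action, and integrate over the circle. It is a graded derivation, and it commutes with restriction. The matrix $(\iota_t\iota_s\theta_1)$ is invertible over $R$ by hypothesis. So the span of the classes $\iota_s\theta_1$ in $H^1(Y,R)$ has a basis $u_1,\dots,u_{2a}$ with
$$\iota_tu_s=\delta_{st}.$$

Let $\mathcal N_0$ be the kernel of $H^*(Y)\to H^*(Y^*)$. It is stable under the $\iota_s$ and under multiplication by the $u_s$. In degree $m$, it is a quotient of $H^m(Y,Y^*)=H_{2c+2g-m}(X_b)$; so it is zero for $m<2c$.

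Suppose $\mathcal N_0\ne0$, and take a nonzero element $x$ of least degree. Then $\iota_sx=0$ for all $s$. Hence
$$\iota_{2a}\cdots\iota_1(u_1\cdots u_{2a}\,x)=x.$$
So $u_1\cdots u_{2a}\,x$ is a nonzero element of $\mathcal N$ of degree at least $2c+2a$, contrary to (3.3.4). Thus $\mathcal N_0=0$, and we may view $\mathcal N$ as a subspace of $F^cH^*(Y^*)$.

On $N\cap B^\circ$, the $u_s$ span a constant subsystem $U$ of $H$. Set $H':=\bigcap_s\operatorname{Ker}(\iota_s|H)$. Then $H=U\oplus H'$. Since $\iota_s\theta\in U$ for all $s$, the class $\theta$ has no component in $U\otimes H'$. So $\theta=\theta_U+\theta'$, where $\theta_U\in\Lambda^2U$ and where $\theta'\in\Lambda^2H'$ is unimodular. Therefore
$$E^{j,\bullet}=\Lambda^\bullet U\otimes W^j\quad\text{where}\quad W^j:=\bigoplus_pH^j\bigl(N^*,IC(\Lambda^pH'\otimes k)\bigr).$$
Here $W^j$ is a Lefschetz module, whose $p$th summand has weight $p-(g-a)$. On the subspace $\Lambda^{2a}U\otimes W^j$, the class $\theta_m$ acts as the operator $e_m$ of $W^j$, because the positive divided powers of $\theta_U$ kill $\Lambda^{2a}U$.

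Suppose $\mathcal N\ne0$. Then $\operatorname{Gr}_F^j\mathcal N$ is a nonzero graded subspace of $E^{j,\bullet}$ for some $j\ge c$. It is stable under the $u_s$ and the $\theta_m$. Multiplying by suitable $u_s$, we find that it has a nonzero intersection with $\Lambda^{2a}U\otimes W^j$. So, by Lemma (2.4)(1), it contains a nonzero element of some $E^{j,i}$ with
$$i\ge2a+(g-a)=g+a.$$
This element lifts to a nonzero element of $\mathcal N$ of degree $i+j\ge c+g+a$, contrary to (3.3.4). Thus (3.3.3) holds.

Now count dimensions. By Poincaré–Lefschetz duality, the image of $H^*(Y)$ in $H^*(Y^*)$ has half the dimension of $H^*(Y^*)$. By Verdier duality on the sphere $\partial N$, the space $E^{j,i}$ is dual to $E^{2c-1-j,\,2g-i}$. Since $\mathcal N_0=0$, it follows that
$$\dim H^*(Y)=\tfrac12\dim H^*(Y^*)=\sum_{j<c}\dim E^{j,\bullet}.$$

Form the spectral sequence of the stalk:
$$S_2^{j,i}=H^j\bigl((Q_i)_b\bigr)\Longrightarrow H^{i+j}(Y).$$
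It is zero outside the columns $0\le j\le c$. For $j<c$, we have $H^j_{\{b\}}(N,Q_i)=0$; so $S_2^{j,i}$ injects into $E^{j,i}$. Moreover, $F^cH^*(Y)\subseteq\mathcal N=0$; so $S_\infty^{c,\bullet}=0$. Hence
$$\dim H^*(Y)=\sum_{j<c}\dim S_\infty^{j,\bullet}\le\sum_{j<c}\dim S_2^{j,\bullet}\le\sum_{j<c}\dim E^{j,\bullet}=\dim H^*(Y).$$
So equality holds throughout. Any nonzero differential would start in a column $j<c$; so there are none. Therefore $S_2^{c,\bullet}=S_\infty^{c,\bullet}=0$.

Thus the first condition in (2.5.1) holds for all the $Q_i$, and the second follows by duality. The induction is finished, and
$${}^p\mathcal H^i(R\pi_*k)=IC(\Lambda^iH\otimes k)\quad\text{for all }i\text{ and }k.\tag{3.3.5}$$

Finally, take coefficients in $R$, and set $P_i:={}^p\mathcal H^i(R\pi_*R)$. For each prime $\ell$ not invertible in $R$, there is an exact sequence of perverse sheaves of $R$-modules:
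$$0\to\operatorname{Cok}(\ell|P_i)\to{}^p\mathcal H^i(R\pi_*\mathbf F_\ell)\to\operatorname{Ker}(\ell|P_{i+1})\to0.$$
The last term vanishes on $B^\circ$, and the middle term satisfies (2.5.1) by (3.3.5). So the last term is zero for every $i$. Hence $P_i\otimes^Lk=IC(\Lambda^iH\otimes k)$ for $k=\mathbf F_\ell$. The same formula holds for $k=\mathbf Q$ by flatness.

Let $M$ be either of the two groups in (2.5.1) for $P_i$. It is a finitely generated $R$-module. By universal coefficients, $M\otimes k$ injects into the corresponding group for $P_i\otimes^Lk$, which is zero. As $k$ is arbitrary, $M=0$. Thus $P_i=IC(\Lambda^iH)$, and (3.3.2) holds. Proposition (2.6) now yields (3.3.1).

## 4. Decomposition

**Lemma (4.1).** *Let $C/B$ be a flat projective family of curves, whose general fiber is smooth and connected of genus $g$. Let $\pi\colon X\to B$ be as in (3.1). Assume that $X$ is a fine moduli space of sheaves on the fibers of $C/B$, that its general fiber is a component of $\operatorname{Pic}(C_t)$, and that the class of sheaves it parameterizes is closed under tensor product with invertible sheaves of degree 0 on every component.*

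(1) *If $C$ carries an invertible sheaf whose degree $n$ on the fibers is a unit in $R$, then $\pi$ has a divided polarization over $R$, with $\theta$ the theta class.*

(2) *Assume so, and let $C_b=\sum m_sC_s$ be a fiber whose multiplicities $m_s$ are units in $R$. Then $b$ admits rank $a$, where $a$ is the sum of the geometric genera of the $C_s$.*

**Proof.** Let $\mathcal F$ be a universal sheaf on $C\times_BX$, let $p$ be the projection to $X$, and let $\mathcal A$ be the given invertible sheaf. Since $\mathcal F$ is flat over $X$, the complexes $\mathcal E:=Rp_*\mathcal F$ and $\mathcal E':=Rp_*(\mathcal F\otimes\mathcal A)$ are perfect. Let $\chi$ be the rank of $\mathcal E$. Set
$$\mu:=\frac{c_1(\mathcal E')-c_1(\mathcal E)}{n}\quad\text{and}\quad\theta_m:=\sum_{i=0}^m\binom{-\chi-i}{m-i}\,c_i(-\mathcal E)\,(-\mu)^{m-i}.$$
These classes have coefficients in $R$.

On a general fiber, $\mathcal F=\mathcal P\otimes p^*\mathcal M$, where $\mathcal P$ is a Poincaré sheaf normalized at a point of $C_t$ and where $\mathcal M$ is invertible. There, $\mu=c_1(\mathcal M)$. So the formula for the Chern classes of a twist shows that $\theta_m$ restricts to $c_m(-Rp_*\mathcal P)$. But $c(-Rp_*\mathcal P)=e^\theta$ by [2, Ch. VIII, §2], and the cohomology of the fiber is torsion free. Thus (1) holds.

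To prove (2), take a neighborhood $V$ of $b$ such that $C_V$ retracts onto $C_b$. Let $\widetilde C_s$ be the normalization of $C_s$. The map
$$H^1(C_V,\mathbf Z)\to\bigoplus_sH^1(\widetilde C_s,\mathbf Z)$$
is surjective. Let $\Gamma$ be the image of a section, and set $T:=\Gamma\otimes S^1$. Then $T$ parameterizes flat line bundles on $C_V$. They have degree 0 on every component of every fiber. So $T$ acts on $\pi^{-1}V$ by tensor product.

On a smooth fiber, an orbit map induces the restriction map
$$\Gamma\to H^1(C_t,\mathbf Z)=H_1(X_t,\mathbf Z).$$
So $\theta$ pulls back, up to sign, to the cup product on $\Gamma$ evaluated on $[C_t]$. But $[C_t]=\sum m_s[C_s]$ in $H_2(C_V)$. Hence this form is the orthogonal sum of the intersection forms of the $\widetilde C_s$, multiplied by the $m_s$. It is unimodular over $R$. As $\pi^{-1}V$ is connected, all the orbit maps are homotopic. Thus (2) holds.

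**Theorem (4.2).** *Let $C/B$ be a flat projective family of connected reduced curves with planar singularities over a smooth variety, with a section through the smooth locus. Let $\pi\colon X\to B$ be a relative fine compactified Jacobian in the sense of [11] and [19]. Assume that $X$ is smooth and that, for each $c$, the curves with total $\delta$-invariant at least $c$ occur in codimension at least $c$. Then*
$$R\pi_*\mathbf Z\cong\bigoplus_{i=0}^{2g}IC(\Lambda^iH)[-i],$$
*and the same formula holds with coefficients in any field. Both assumptions are satisfied if $C/B$ is versal for the singularities of each fiber.*

**Proof.** The last assertion is proved in [19] for smoothness and in [10] for the codimension.

By [11] and [19], the map $\pi$ is proper, its fibers are connected of pure dimension $g$, and there is a universal sheaf. Stability is unaffected by tensor product with a sheaf of multidegree 0. The section gives an invertible sheaf of degree 1. So Lemma (4.1) applies with $R=\mathbf Z$.

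Let $Z\subset B$ have codimension $c\ge1$, and let $b\in Z$ be general. Say $C_b$ has $s$ components and total invariant $\delta$. Then $\delta\le c$, and $b$ admits rank
$$a=g-\delta+s-1\ge g-c+s-1.$$
If $a>g-c$, then (A) holds. Otherwise $s=1$; so $X_b$ is irreducible by [1], and (B) holds. Theorem (3.3) now yields the assertion.

**Corollary (4.3).** *Let $C_0$ be a connected reduced projective curve with planar singularities. Then any two fine compactified Jacobians of $C_0$ have isomorphic integral cohomology groups.*

**Proof.** Embed $C_0$ in an algebraic versal family. After passing to an étale neighborhood, we may assume that the family has a section through the smooth locus, and that both compactified Jacobians extend over it; see [19] and [22]. For both extensions, $H$ is the first cohomology of the smooth curves. Take stalks in Theorem (4.2).

**(4.4)** *Sheaves on surfaces.* Fix coprime integers $n\ge1$ and $d$. We consider two families in which nonreduced curves appear.

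In the *plane case*, assume $n\ge3$. Set $S:=\mathbf P^2$ and $B:=|\mathcal O(n)|$. Let $X$ be the moduli space of stable sheaves of dimension 1, degree $n$, and Euler characteristic $d$. Let $\pi$ send a sheaf to its Fitting support.

In the *Higgs case*, fix a smooth projective curve $\Sigma$ of genus at least 2, with canonical sheaf $\omega$, and an invertible sheaf $L$ with $\deg L>\deg\omega$. Let $S$ be the total space of $L$, and set $B:=\bigoplus_{i=1}^nH^0(\Sigma,L^i)$. Let $X=X_L$ be the moduli space of stable pairs $(E,\varphi\colon E\to E\otimes L)$ of rank $n$ and degree $d$. Let $\pi$ be the Hitchin map. By [3], we may view $B$ as a family of compact curves in $S$, and $X$ as a moduli space of sheaves on them.

In both cases, $X$ is a smooth variety with a universal sheaf, and $\pi$ is proper with fibers of dimension $g$, the arithmetic genus of the curves. For the plane case, see [14] and [16]; for the Higgs case, see [24] and [5]. The fiber over an integral curve is its compactified Jacobian.

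For a compact curve $D\subset S$, set $\epsilon(D):=-K_S\cdot D$. Then $\epsilon(D)>0$, and Riemann–Roch gives
$$\dim B=\epsilon(C_b)+g-1.\tag{4.4.1}$$
We also use the Severi bound; see [8] and [10]. It says that a family of distinct integral curves $D\subset S$ of geometric genus $a$ has dimension at most $h^0(\widetilde D,\omega_{\widetilde D}\otimes K_S^{-1})$, which is equal to
$$\epsilon(D)+a-1.\tag{4.4.2}$$

**Theorem (4.5).** *Under the conditions of (4.4), Formulas (3.3.1) and (3.3.2) hold with $R=\mathbf Z[1/n]$ in the plane case, and also in the Higgs case if $L\otimes\omega^{-1}$ is globally generated. They hold with $R=\mathbf Z[1/n!]$ in the Higgs case for every $L$.*

**Proof.** The universal curve carries an invertible sheaf of degree $n$. So Lemma (4.1)(1) provides a divided polarization. By Theorem (3.3), it remains to prove that each subvariety $Z$ of codimension $c\ge1$ is harmless. Let $b\in Z$ be general. Write $C_b=\sum_{j=1}^sm_jC_j$, and let $a$ be the sum of the geometric genera of the $C_j$.

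First, suppose all the $m_j$ are units in $R$. Then $b$ admits rank $a$ by Lemma (4.1)(2). Apply the bound (4.4.2) to each component, and use (4.4.1). The result is
$$c\ge(g-a)+(s-1)+\sum_j(m_j-1)\,\epsilon(C_j).$$
So (A) holds unless $C_b$ is integral and $c=g-a$; then (B) holds by [1].

Note that $m_j\le n$, and that $m_1$ divides $n$ if $s=1$. Thus the last assertion is proved. For the others, we may assume $s\ge2$. Also, $K_S^{-1}$ is then globally generated. Let us verify (C).

Write $C_b=C'+C''$, where $C'$ and $C''$ are nonzero and have no common component. Since $b$ is general, this decomposition extends holomorphically over a neighborhood of $b$ in $Z$. Take a general anticanonical curve $G\subset S$. In the plane case, $G$ is a smooth cubic. In the Higgs case, take $G$ to be the union of the fibers over a general member $D$ of $|L\otimes\omega^{-1}|$. Then $G$ avoids $C'\cap C''$, and meets each of $C'$ and $C''$ in a nonempty finite set.

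Fix a coordinate $z$ on $G$ near each of these points. In the plane case, use a branch of the elliptic integral. In the Higgs case, use the residue, identifying $L$ with $\omega(D)$. For $t\in B$ near $b$, let $\kappa'(t)$ be the sum of the values of $z$ at those points of the cycle $C_t\cdot G$ that lie near $C'$. Define $\kappa''(t)$ similarly. These two functions are holomorphic.

When a compact curve moves, the sum of $z$ over its whole intersection with $G$ remains constant. In the plane case, this is Abel's theorem. In the Higgs case, it is the residue theorem for the trace of the Higgs field. Applying this fact to $C_t$, we find that $\kappa'+\kappa''$ is constant near $b$. Applying it to the deformations of $C'$, we find that $\kappa'$ is constant on $Z$ near $b$. So it remains to prove that $\kappa'\circ\pi$ is a submersion at each point $F$ of $X_b$.

Since $F$ is pure, the sequence $0\to F\otimes K_S\to F\to F_G\to0$ is exact. It yields the exact sequence
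$$\operatorname{Ext}^1_S(F,F)\xrightarrow{\ \rho\ }\operatorname{Ext}^1_G(F_G,F_G)\longrightarrow\operatorname{Ext}^2_S(F,F\otimes K_S).$$
The first term is the tangent space of $X$, and $\rho$ is the differential of restriction to $G$. The last term is dual to $\operatorname{Hom}(F,F)=\mathbf C$. So the image of $\rho$ has codimension at most 1.

Write $F_G=F'\oplus F''$, with $F'$ supported on $C'$ and $F''$ on $C''$. As $F'$ deforms, the trace of $z$ on $H^0(F')$ varies. Let $\lambda'$ be its differential, and define $\lambda''$ similarly. Since forming the Fitting support commutes with restriction,
$$d(\kappa'\circ\pi)=\lambda'\circ\rho\quad\text{and}\quad d(\kappa''\circ\pi)=\lambda''\circ\rho.$$
We may translate $F'$ and $F''$ along $G$ independently; so $\lambda'$ and $\lambda''$ are linearly independent. But $\lambda'+\lambda''$ vanishes on the image of $\rho$. Therefore $\lambda'$ does not. Thus (C) holds with $\kappa:=\kappa'-\kappa'(b)$, and the proof is complete.

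**Corollary (4.6).** *Assume $L_0=\omega$ or $\deg L_0>\deg\omega$. Let $\pi_0$ be the Hitchin map of the moduli space $X_{L_0}$ of stable $L_0$-twisted Higgs bundles of rank $n$ and degree $d$ prime to $n$. Then $R\pi_{0*}\mathbf Z[1/n]$ is the direct sum of its shifted perverse cohomology sheaves, and its isomorphism class is independent of $d$.*

**Proof.** We use the vanishing cycle argument of Maulik and Shen [17]. Take a reduced divisor $D$ so large that, for $L:=L_0(D)$, the sheaf $L\otimes\omega^{-1}$ is globally generated and of positive degree. Trivialize $L|D$, using residues if $L_0=\omega$. Set $W:=\mathfrak{gl}_n^D$ if $L_0\ne\omega$. If $L_0=\omega$, let $W$ be the hyperplane in $\mathfrak{gl}_n^D$ on which the traces sum to 0. Evaluating $\varphi$ on $D$ gives a map
$$X_L\to[W/PGL_n^D].$$

This map is smooth. Indeed, frame $E$ along $D$. Then the cokernel of the differential of the map to $\mathfrak{gl}_n^D$ embeds in
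$$\mathbf H^2\bigl(\mathcal End(E)(-D)\to\mathcal End(E)\otimes L_0\bigr).$$
By Serre duality, this space is dual to the space of maps $E\to E\otimes\omega\otimes L_0^{-1}$ commuting with $\varphi$. By stability, it has dimension 1 if $L_0=\omega$, and dimension 0 otherwise.

The quadratic form $q:=\sum_{p\in D}\operatorname{tr}\varphi(p)^2$ is nondegenerate on $W$. Set $R:=\mathbf Z[1/n]$. Then $\phi_q(R_W)$ is $R[-\dim W]$ supported at the origin, and the connected group $PGL_n^D$ acts trivially on it. The preimage of the origin in $X_L$ is $X_{L_0}$. On the other hand, on $X_L$, the function $q$ is pulled back from the Hitchin base. So smooth base change, properness, and Theorem (4.5) yield
$$R\pi_{0*}R\,[-\dim W]\cong\phi_q(R\pi_*R)\cong\bigoplus_i\phi_q\bigl(IC(\Lambda^iH)\bigr)[-i].$$
The functor $\phi_q$ is $t$-exact. And $H$ is the first cohomology of the smooth spectral curves, so it is independent of $d$. Both assertions follow.

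**Remark (4.7).** In the plane case, Formula (3.3.1) holds over $\mathbf F_\ell$ if and only if $\ell$ does not divide $n$.

Indeed, Theorem (4.5) gives one direction. Conversely, if the formula holds, then the invariant class $\theta$ lifts to $H^2(X,\mathbf F_\ell)$. By Markman's theorem [15], the ring $H^*(X,\mathbf Z)$ is torsion free, and it is generated by the Chern classes of the complexes $Rp_*(\mathcal F\otimes V)$ with $V\in K(\mathbf P^2)$. Here $\mathcal F$ is any universal sheaf.

If $V$ has rank $r$ and degree $v$, then, in the notation of Lemma (4.1), the first Chern class restricts on a smooth fiber to
$$r(d\mu-\theta)+v\,n\mu.$$
Choose $V_0$ with $r_0d+v_0n=1$. Twist $\mathcal F$ so that the determinant of $Rp_*(\mathcal F\otimes V_0)$ is trivial. Then $\mu=r_0\theta$ on the fiber. So $d\mu-\theta=-v_0n\theta$ and $n\mu=r_0n\theta$. Hence every class in $H^2(X,\mathbf Z)$ restricts to a multiple of $n\theta$. If $\ell$ divides $n$, then $\theta$ therefore does not lift to $H^2(X,\mathbf F_\ell)$.
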